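\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\sP}{\mathsf P}
\newcommand{\sL}{\mathsf L}
\newcommand{\ep}{\varepsilon}
\newcommand{\step}[1]{\smallskip\noindent$\bullet$ \textit{#1}}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dive}{div}

\title[Strict positivity of Coulomb densities]{Strict positivity of Coulomb densities\\ and the Kohn--Sham potential of a molecule}
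\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the ground state density of every atom and molecule is strictly positive at every point of space, nuclei included, as conjectured by Fournais, Hoffmann-Ostenhof, Hoffmann-Ostenhof and {\O}stergaard S{\o}rensen. We also prove that, from four electrons on, the on-top pair density of an eigenstate vanishes identically only when the spin is maximal. From the first result we deduce that every atom and molecule has an exact ensemble Kohn--Sham potential, whose Hartree-exchange-correlation part is locally bounded.
\end{abstract}
\maketitle

Density Functional Theory replaces interacting electrons by non-interacting ones with the same ground state density. Whether this is possible is a question about the range of the potential-to-ground state map. It was asked by Lieb \cite[Question 8]{Lieb}, and Garrigue \cite{Gar21} showed that the associated inverse problem is ill-posed. The first obstruction is elementary. A non-interacting ground state density has no zero, because the lowest orbital has none. For interacting fermions no Perron--Frobenius argument is available, and the absence of zeros in atoms and molecules was left as a conjecture in \cite{FHHS08}.

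Here we prove this conjecture. We show that a Coulomb eigenfunction with enough electrons cannot vanish identically when one electron is frozen at a point, even at a nucleus of a molecule. Nor can it vanish identically when two electrons meet, unless it is antisymmetric in them. We then construct the Kohn--Sham potential of an arbitrary molecule.

The main argument is not variational, and it applies to excited states. It relies on the Coulomb form of the interaction, and it gives no quantitative lower bound.

\section{Main results: positivity of the densities}

\subsection{Definitions}
We consider finitely many nuclei with charges $Z_k>0$ at distinct points $R_k\in\R^3$, and the operator
\[
H=\sum_{i=1}^N\big(-\Delta_i+v(x_i)\big)+\sum_{i<j}\frac1{|x_i-x_j|},\qquad v(x)=-\sum_k\frac{Z_k}{|x-R_k|}.
\]
An \emph{eigenfunction} is a nonzero $\psi\in H^2(\R^{3N})$ with $H\psi=E\psi$. No symmetry is required, and $E$ may be embedded in the essential spectrum. Eigenfunctions are continuous \cite{Kato}. An \emph{eigenstate} is a normalized eigenvector $\Psi$ of $H$ in $\bigwedge^NL^2(\R^3,\C^2)$. Its density and its on-top pair density are
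\begin{align*}
\rho_\Psi(x)&=N\int|\Psi(x,x_2,\dots,x_N)|^2\,dx_2\cdots dx_N,\\
\rho^{\rm top}_\Psi(x)&=\tbinom N2\int|\Psi(x,x,x_3,\dots,x_N)|^2\,dx_3\cdots dx_N,
\end{align*}
where spins are summed. When we speak of ground states, we assume that $v$ binds $N$ electrons, that is, the fermionic ground state energy lies below the essential spectrum. By Zhislin's theorem, this holds for neutral and positively charged systems. Ground states then decay exponentially \cite{Agmon,Simon}.

\subsection{Non-vanishing on slices and on collision planes}
Our central result is the following.

\begin{theorem}[Non-vanishing of traces]\label{main}
Let $\psi$ be an eigenfunction of $H$.

\textup{($i$ -- One frozen electron).} Let $N\ge3$ and $x_0\in\R^3$, and assume that some nucleus is different from $x_0$. Then $\psi$ does not vanish identically on $\{x_1=x_0\}$.

\textup{($ii$ -- Two colliding electrons).} Let $N\ge4$. If $\psi$ vanishes identically on $\{x_i=x_j\}$ for some $i\ne j$, then $\psi$ is antisymmetric in $x_i$ and $x_j$.
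\end{theorem}

With two or more nuclei, $(i)$ applies to every point of $\R^3$.

\begin{remark}
The excluded cases correspond to actual obstructions. An atomic eigenfunction of the form $(x_1\times x_2)_3\,f$ with $N=2$ vanishes when $x_1$ lies on the third axis. One of the form $\det(x_1,x_2,x_3)f$ with $N=3$ vanishes when $x_1$ is at the nucleus and when $x_1=x_2$, whatever its permutation symmetry. Here $f$ is invariant under $O(3)$, and these forms characterize symmetry sectors of $H$.
\end{remark}

\subsection{The one-body density and the on-top density}

\begin{theorem}[Strict positivity]\label{pos}
For every $N\ge1$, every choice of nuclei and every ground state $\Psi$, we have $\rho_\Psi(x)>0$ for all $x\in\R^3$.
\end{theorem}

This is the conjecture of \cite[Remark 1.3 (iii)]{FHHS08}. That paper proves that the spherical average of an atomic ground state density is positive at every radius $r\ge0$, and we use its case $r=0$. The statement is false for general interactions: in \cite[Theorem 12]{CDG}, smooth potentials are constructed for which a spin-triplet ground state density vanishes on a line. Positivity of the density appears as a hypothesis in other parts of the theory, for instance in \cite{Lammert,LLO}.

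\begin{corollary}[Presence of the electron--electron cusp]\label{top}
Let $\Psi$ be an eigenstate with $N\ge4$. Then $\rho^{\rm top}_\Psi\equiv0$ if and only if $\Psi$ has total spin $N/2$.
\end{corollary}

For exponentially decaying atomic eigenfunctions, Sobolev \cite{Sob} proved that the eigenvalues $n_k$ of the one-body density matrix satisfy $k^{8/3}n_k\to A^{8/3}$. The constant $A$ is zero exactly when $\psi$ vanishes on all the planes $\{x_i=x_j\}$. For $N\ge4$, Theorem~\ref{main} therefore gives $A>0$ unless $\psi$ is totally antisymmetric. We do not know whether Corollary~\ref{top} holds for three-electron ground states.

Let us describe the proof of Theorem~\ref{main}. We continue the distance from electron 3 to a nucleus to imaginary values. It then becomes a time, and Schr\"odinger's equation becomes a wave equation (Section~\ref{s3}). At time zero, the collision of electrons 1 and 2 emits a nonzero singular wave (Section~\ref{s4}). If $\psi$ vanishes on a plane, this wave must reach the plane without leaving a trace on it (Section~\ref{s5}). This remains true when the direction of electron 3 moves along complex loops, and we obtain too many conditions on the wave (Section~\ref{s6}).

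The tools are classical: the passage from elliptic to hyperbolic equations \cite{Garabedian}, Agmon estimates \cite{Agmon}, conical expansions \cite{Kon} and progressing waves \cite{Lax}. The use of monodromy along complex trajectories is in the spirit of Ziglin \cite{Ziglin}.

\section{Main results: consequences for the Kohn--Sham problem}

\begin{theorem}[Existence of the Kohn--Sham potential]\label{ks}
Let $\rho$ be the density of a ground state of $H$, or of a mixture of ground states. There is a real function $v_{\rm Hxc}\in L^\infty_{\rm loc}(\R^3)$ with the following properties. The operator $-\Delta+v+v_{\rm Hxc}$ is bounded below on $C_c^\infty(\R^3)$. If $h_{\rm ks}$ denotes its Friedrichs extension, there is an operator $\gamma$ on $L^2(\R^3)$, of density $\rho$ and finite kinetic energy, such that
\begin{equation}\label{aufbau}
2\cdot\mathbf 1(h_{\rm ks}<0)\le\gamma\le2\cdot\mathbf 1(h_{\rm ks}\le0).
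\end{equation}
\end{theorem}

The factor 2 accounts for spin. By \eqref{aufbau}, $\rho$ is the density of a mixture of ground states of $N$ non-interacting electrons in the potential $v+v_{\rm Hxc}$. This potential has exactly the same nuclear singularities as $v$.

Representability theorems are known on lattices \cite{CCR} and in one dimension \cite{Sutter}. In three dimensions, a molecule whose density has no Kohn--Sham potential in $L^{3/2}+L^\infty$ is constructed in \cite{OAI}. Theorem~\ref{ks} shows that such a failure can only come from the behavior at infinity, which we do not control. We do not claim that $\gamma$ comes from a single determinant.

Theorem~\ref{ks} implies Theorem~\ref{pos} by Harnack's inequality, so positivity cannot be bypassed. Once positivity is known, the construction in Section~\ref{s7} is short. It adapts the use of stability in the regularity theory of harmonic maps into spheres \cite{SU,KS,Vin}.

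\section{Proofs: turning a radius into a time}\label{s3}

\subsection{The setting}
Throughout Sections \ref{s3}--\ref{s6} we assume that Theorem~\ref{main} fails. We relabel the electrons, take a real or imaginary part, and in $(ii)$ take the symmetric part. This gives a real eigenfunction $\psi$ in one of two situations.
\begin{itemize}
\item[(A)] $N\ge3$, and $\psi$ vanishes for $x_1=x_0$.
\item[(B)] $N\ge4$, and $\psi$ is symmetric in $x_1,x_4$ and vanishes for $x_1=x_4$.
\end{itemize}
We put the origin at a nucleus, different from $x_0$ in case (A), and call its charge $Z$. We write $x_3=\zeta=b\omega$ with $b=|\zeta|$, and collect the other positions in $x\in\R^{3N-3}$. Let $\Pi\subset\R^{3N-3}$ be the plane on which $\psi$ vanishes. In case (B), \emph{mirror image} refers to the exchange of $x_1$ and $x_4$. Dot products and squares of complex vectors are always bilinear.

We use two systems of orthonormal coordinates for $x$. The first is $(\xi,y)$, where $\xi=(x_1-x_2)/\sqrt2=a\theta$ and $a=|\xi|$. The second is $(\eta,x')$, where $x'\in\Pi$ and $\eta=c\sigma$ with $c=|\eta|$. Here $\eta=x_1-x_0$ in case (A) and $\eta=(x_1-x_4)/\sqrt2$ in case (B). Then $\xi=\alpha\eta+\xi'(x')$, with $\alpha=1/\sqrt2$ or $\alpha=1/2$ respectively. The function
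\[
a_*=|\xi'|-\alpha c
\]
satisfies $|\nabla a_*|=1$. Where it is positive, it is the minimum of $a$ over $\sigma\in S^2$, attained at $\sigma_*=-\xi'/|\xi'|$.

Fix $x^*\in\Pi\cap\{\xi=0\}$ with no more coincidences between particles than these two conditions impose. A \emph{tip} is a point $\bar x\in\Pi$, close enough to $x^*$, with $\bar x_1\ne\bar x_2$. We write
\[
\bar x_1=x_0,\qquad \bar x_2=x_0-2e,\qquad d=x_0-e,\qquad\tau=\sqrt2\,|e|,
\]
which defines $x_0$ in case (B). The \emph{ray} of the tip is the line $x(\lambda)$ given by $x_1=d+\lambda e$, $x_2=d-\lambda e$ and $x_j=\bar x_j$ for $j\ge4$. For $0\le\lambda\le1$ we have $a=a_*=\lambda\tau$ on the ray, and $c$ and $|\xi'|$ are affine in $\lambda$. The starting points $x(0)$ of the rays fill an open subset of $\{\xi=0\}$. For small $\ep\ge0$ we set
\[
\cC_\ep=\{(t,x):\ t\ge0,\ |x-\bar x|\le\tau+\ep-t\}.
\]
On $\cC_\ep$ we have $a\ge t-\ep$. On $\cC_0$, the equality $a=t$ holds only at the points $(\lambda\tau,x(\lambda))$. The only collision planes in $x$ which can meet $\cC_\ep$ are $\Pi$, $\{\xi=0\}$ and, in case (B), the mirror image of the latter.

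With $b=iT$, the function $\phi=b\psi$ formally solves
\begin{equation}\label{wave}
P\phi=0,\qquad P=\partial_T^2-\Delta_x+\frac qc+\cV.
\end{equation}
Here $q/c$ is the Coulomb term which is singular on $\Pi$, and $q=0$ if there is none. The operator $\cV$ is $T^{-2}\Delta_\omega-E$ plus the rest of the potential, evaluated at $x_3=iT\omega$.

\subsection{Continuation to the right half-plane}
Let $\Lambda$ be the operator on $L^2(S^2,d\omega)$ equal to $\ell$ on spherical harmonics of degree $\ell$.

\begin{proposition}\label{cont}
There are $\ep_0,C_0>0$, depending only on $N$, with the following property. Let $u$ be a vector-valued $H^2$ function on the ball $B_2\subset\R^{3N}$ such that
\[
\Delta u=\Big(V_1(x)+\frac{V_2(x)}b+U\Big)u,\qquad U=\sum_\beta U_\beta(x)\zeta^\beta.
\]
Assume that the matrices satisfy $|V_1|\le\ep_0\sum_{i=1}^3\operatorname{dist}(x,\Pi_i)^{-1}$ for some affine planes $\Pi_i$ of codimension three, $|V_2|\le\ep_0$, and $\sum_\beta4^{|\beta|}\|U_\beta\|_\infty\le\ep_0$. Then $b\mapsto u(x,b\omega)$ extends holomorphically to $\{\re b>0,\ |b|<1/8\}$, and
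\[
\|2^\Lambda u(b)\|_{H^1(\{|x|<1/8\},L^2(S^2))}\le C_0(\re b)^{-C_0}\|u\|_{L^2(B_2)}.
\]
\end{proposition}

\begin{proof}
\step{Decay of high harmonics.} Multiplication by $\omega_i$ is a sum $\omega_i^++\omega_i^-$, where $\omega_i^\pm$ shifts $\ell$ by $\pm1$ and has norm at most one. Define $\varphi\ge0$ by $2b\sinh\varphi=(1-|x|^2-b^2)_+$. Then $|\nabla\varphi|\le1/b$ and $be^\varphi\le2$ on $B_2$, and $be^\varphi\ge1/2$ for $|x|,b\le1/2$. For $\Theta=\exp(\min(\Lambda,n)\min(\varphi,n))$ we get $\|\Theta\zeta_i\Theta^{-1}\|\le4$, hence $\|\Theta U\Theta^{-1}\|\le\ep_0$.

Let $\chi\in C_c^\infty(B_2)$ be radial and equal to one on $B_1$, and put $w=\chi\Theta u$. We test the equation against $\chi^2\Theta^2u$. On harmonics of degree $\ell$, the centrifugal term $\ell(\ell+1)/b^2$ dominates $\ell^2|\nabla\varphi|^2$. The inequalities of Hardy and Poincar\'e therefore give
\[
\|\nabla_{x,b}w\|^2\le C\|u\|^2+C\ep_0\|\nabla_{x,b}w\|^2.
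\]
We choose $\ep_0$ small and let $n\to\infty$. On $\{|x|,b<1/2\}$, this bounds $W=(4b)^{-\Lambda}u$ in $H^1(b^2db\,dx)$, together with all the $\Lambda^jW$. Moreover
\begin{equation}\label{epd}
\partial_b^2W+\frac{2\Lambda+2}b\,\partial_bW+\Delta_xW=\Big(V_1+\frac{V_2}b+\widetilde U(b)\Big)W,
\end{equation}
where $\widetilde U$ is obtained from $U$ by replacing $\zeta_i$ with $\frac14\omega_i^++4b^2\omega_i^-$. For complex $|b|\le1/2$, the operator $\widetilde U(b)$ is holomorphic and bounded on the domain of each $\Lambda^j$. By interior elliptic estimates, each $\Lambda^j\partial_b^iW(b)$ is bounded in $H^2(\{|x|<3/8\})$ by a negative power of $b$ times $C\|u\|_{L^2}$, for $0<b\le1/8$.

\step{The hyperbolic problem.} On the line $b=h+it$, with $0<h<1/8$, equation \eqref{epd} becomes
\[
\partial_t^2W+\frac{i(2\Lambda+2)}b\,\partial_tW-\Delta_xW=-\Big(V_1+\frac{V_2}b+\widetilde U(b)\Big)W.
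\]
Since $\re(i/b)=t/|b|^2$, the left side is a damped wave operator on each harmonic, in both time directions away from $t=0$. Its energy is non-increasing and its propagation speed is one. The right side, extended by zero for $|x|>1/2$, maps $H^1$ to $L^2$ with norm at most $C/|b|$. Duhamel iteration thus solves the Cauchy problem in $H^1\times L^2$ for $|t|\le1/8$. The propagation speed is still one, and the norm is at most $C\exp(C\int dt/|b|)\le Ch^{-C}$.

We take the data $(W(h),i\partial_bW(h))$, cut off outside $\{|x|\le1/4\}$, and call the solution $W(h,t)$. The function $(\partial_t-i\partial_h)W(h,t)$ solves the same equation. By \eqref{epd}, its Cauchy data vanish for $|x|<1/4$. Hence $W(h,t)$ is holomorphic in $h+it$ for $|x|<1/8$. We conclude by setting $u(b)=(4b)^\Lambda W$.
\end{proof}

After a rescaling, the proposition applies to $\psi$ near $(x^*,0)$. The weight $2^\Lambda$ makes $\phi$ holomorphic in $\omega$ on a neighborhood of $S^2$ in the quadric $\cQ=\{\omega\in\C^3:\omega^2=1\}$. For $T=t-ih$ with $h>0$ small, $\phi$ solves \eqref{wave} near $\cC_\ep$, so it is $H^2$ in $x$. Its trace on $\Pi$ is holomorphic in $b$, and is therefore zero.

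\section{Proofs: the wave emitted by two simultaneous collisions}\label{s4}

\subsection{The expansion at $\xi=\zeta=0$}
Near the starting point of a ray we have
\begin{equation}\label{corner}
\Delta_{\xi,\zeta}\psi=\Big(\frac1{\sqrt2\,a}-\frac Zb+U-\Delta_y\Big)\psi,
\end{equation}
where $U(\xi,\zeta,y)$ is analytic and even in $\xi$. By difference quotients, $\psi$ is smooth in $y$ with values in $H^2$ of a ball of $\R^6$. We write $u=O_2(r^s)$ when $\sum_{j\le2}r^j\|\nabla^ju\|_{L^2(B_r)}\le Cr^{s+3}$ for small balls $B_r\subset\R^6$. A function is \emph{log-homogeneous} of degree $n$ if it is a polynomial in $\log|(\xi,\zeta)|$ whose coefficients are homogeneous of degree $n$.

\begin{lemma}\label{exp}
There are functions $u_n$, not all zero, such that $\psi-\sum_{n<M}u_n$ and its $y$-derivatives are $O_2(r^{M-1/2})$ for every $M$, locally uniformly in $y$. Each $u_n$ is a finite combination, with coefficients smooth in $y$, of log-homogeneous $H^2_{\rm loc}$ functions of degree $n$. It contains finitely many spherical harmonics in $\theta$ and $\omega$.
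\end{lemma}

\begin{proof}
We use the following standard property of the Laplacian \cite{Kon}. Let $s>-1$ be non-integer, and let $u\in H^2$ solve $\Delta u=g+f$, where $g\in L^2_{\rm loc}$ is log-homogeneous and $\|f\|_{L^2(B_r)}\le Cr^{s+1}$. Then $u$ is the sum of a log-homogeneous solution of $\Delta u'=g$, a harmonic polynomial and a remainder $O_2(r^s)$. This decomposition is linear and continuous, and it commutes with rotations.

By the Hardy--Rellich inequality, $\psi=O_2(r^{-1})$. By Hardy's inequality, the right side of \eqref{corner} loses only one power of $r$. The property above then gives $\psi=O_2(r^{-1/2})$, and each further application produces one more term $u_n$. If all the $u_n$ were zero, $\psi$ would vanish to infinite order at a point. This is excluded by strong unique continuation, which holds for many-body operators with potentials in $L^p_{\rm loc}(\R^3)$, $p>2$ \cite{Gar20}.
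\end{proof}

A harmonic component of $ab\,u_n$, of degrees $(\ell,\ell')$, can be written $a^{n+2}\sum_kg_k(s)\log^ka$ with $s=b/a$. By \eqref{corner}, the expression
\begin{equation}\label{ode}
(1+s^2)g_k''-2(n+1)sg_k'+\Big((n+1)(n+2)-\ell(\ell+1)-\frac{\ell'(\ell'+1)}{s^2}\Big)g_k
\end{equation}
is a combination, with coefficients in $\C[s,1/s]$, of the functions with smaller $n$ or larger $k$ and of their first derivatives. Hence $g_k$ continues analytically along every path avoiding $0$ and $\pm i$. The point $s=i$ is regular singular, with exponents $0$ and $n+2$. By induction, near this point $g_k$ is a polynomial in $\log(s-i)$ with holomorphic coefficients, and the coefficients of the positive powers vanish at $i$. We always reach $\pm i$ through $\re s>0$.

\subsection{The logarithms are present}
The mechanism of the next proof is that multiplication by a smooth function does not preserve the smooth vectors of a Coulomb Hamiltonian. This was pointed out in another context in \cite{FLLS}.

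\begin{proposition}\label{logs}
At least one $u_n$ has a logarithmic term at $s=i$.
\end{proposition}

\begin{proof}
Assume the contrary. Since $\psi$ is real, there is no logarithm at $-i$ either.

\step{Each $u_n$ is a polynomial in $\xi,\zeta,a,b$.} Assume this for smaller $n$. Let $w(a,b)$ be a component of $u_n$ divided by $a^\ell b^{\ell'}$. Then
\[
\Big(\partial_a^2+\frac{2\ell+2}a\partial_a+\partial_b^2+\frac{2\ell'+2}b\partial_b\Big)w\in a^{-1}\C[a,b]+b^{-1}\C[a,b].
\]
The exponents at $s=0$ are $0$ and $-2\ell'-1$, and the second is excluded because $u_n\in H^2$. Going down from the highest power of $\log a$, we find that all the coefficients are holomorphic at $s=0$. Thus $w(1,s)$ is entire. In the same way, $w=b^{n-\ell-\ell'}\sum_k\tilde g_k(a/b)\log^kb$ with $\tilde g_k$ holomorphic at $0$. Since $w(1,s)$ is single-valued at infinity, only $\tilde g_0$ survives, and $w$ is a polynomial.

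\step{The formal cusp conditions.} Consider $\sL=\Delta-\beta/r$ in $\R^3$. It acts on formal sums of terms $r^jY_\ell$, where $Y_\ell$ is a harmonic polynomial, homogeneous of degree $\ell$. We define series $\mathsf e_{\ell,j}=r^{2j}(1+\beta\gamma_{\ell,j}r+\cdots)$, for $j\ge0$, by
\[
\sL(\mathsf e_{\ell,j}Y_\ell)=2j(2j+2\ell+1)\,\mathsf e_{\ell,j-1}Y_\ell.
\]
Then $(2j+1)(2j+2\ell+2)\gamma_{\ell,j}=1+2j(2j+2\ell+1)\gamma_{\ell,j-1}$. By induction on $j$, the number $(2j+2\ell+3)\gamma_{\ell,j}$ is positive and decreasing in $\ell$. Hence $\gamma_{\ell,j}$ is strictly decreasing in $\ell$.

Let $\sP$ be the projection onto the odd powers of $r$, along the formal span of the $\mathsf e_{\ell,j}Y_\ell$. It does not lower the degree, it satisfies $\sP\sL=\sP\sL\sP$, and the leading part of $\sP\sL\sP$ is $\Delta$. If $Y$ is a homogeneous polynomial of degree $l$, then $\sP Y(1-\sP)$ raises the degree by at least $l+1$, and it vanishes if $l=0$. Finally
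\begin{equation}\label{shift}
\sP(\mathsf e_{\ell,j}Y_{\ell+l})=\beta(\gamma_{\ell,j}-\gamma_{\ell+l,j})\,r^{2j+1}Y_{\ell+l}+\cdots.
\end{equation}

\step{The obstruction.} We use these objects in $\xi$ with $\beta=1/\sqrt2$, and in $\zeta$ with $\beta=-Z$. We identify $\psi$ with the series $\sum u_n$. Its first nonzero term $u_{n_0}$ is a harmonic polynomial. Equation \eqref{corner} reads $(\sL_\xi+\sL_\zeta+\Delta_y)\psi=U\psi$. The operator $\Delta_{\xi,\zeta}$ is injective on series containing only odd positive powers of $b$, as one sees from the lowest power, and likewise for $a$. Applying $\sP_\zeta$ to the equation, we find that $\sP_\zeta\psi$ starts at degree at least $n_0+4$. Since $U$ is even in $\xi$, the series $\sP_\xi\psi$ starts at degree at least $n_0+5$.

We now apply $\sP_\xi\sP_\zeta$. The parts $(1-\sP_\zeta)\sP_\xi\psi$ and $(1-\sP_\xi)\sP_\zeta\psi$ contribute to $\sP_\xi\sP_\zeta U\psi$ only from degree $n_0+7$ on. The part $(1-\sP_\xi)(1-\sP_\zeta)\psi$ contributes from degree $n_0+5$ on. We call $g$ its contribution of that degree. It comes from $u_{n_0}$ and from the first Taylor term of $U$ involving both variables,
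\[
U_{21}=-\tfrac12(\xi\cdot\nabla_d)^2(\zeta\cdot\nabla_d)|d|^{-1},\qquad d=(x_1+x_2)/2.
\]
This polynomial is nonzero, and harmonic in $\xi$ and in $\zeta$. If $g\ne0$, the first term $w$ of $\sP_\xi\sP_\zeta\psi$ must satisfy $\Delta_{\xi,\zeta}w=g$.

Fix $y$ with $u_{n_0}\ne0$, and take a nonzero component $Y(\xi,\zeta)\sum_{i=0}^Ip_ia^{2i}b^{2(I-i)}$ of $u_{n_0}$, with $Y$ harmonic of degrees $(\ell,\ell')$ and $\ell+\ell'$ maximal. Since this component is harmonic, the $p_i$ are nonzero and alternate in sign. The component $Y'$ of $U_{21}Y$ of degrees $(\ell+2,\ell'+1)$ is nonzero, because $\C[\xi,\zeta]/(\xi^2,\zeta^2)$ is an integral domain. By \eqref{shift} and maximality, the corresponding component of $g$ is $Y'\sum_{i=0}^Ig_ia^{2i+1}b^{2(I-i)+1}$, and the $g_i$ are again nonzero and alternating.

The $Y'$ component of $w$ is of the form $\sum_{i=0}^{I+1}w_ia^{2i+1}b^{2(I+1-i)+1}$. Since $g$ contains neither $1/a$ nor $1/b$, we have $w_0=w_{I+1}=0$. The remaining equations are $A_iw_{i+1}+B_iw_i=g_i$ with $A_i,B_i>0$. Starting from $w_0=0$, they force $w_{i+1}$ to be nonzero, with the sign of $g_i$. This contradicts $w_{I+1}=0$.
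\end{proof}

\subsection{The wave and its branches}
Let $z=a-T=a(1+is)$. For $k\ge1$, let $f_{0,k}(z)=\log^kz$ and $f_{j+1,k}(z)=\int_0^zf_{j,k}$. A \emph{wave with phase $z$} is a formal series
\[
\Phi=\sum_{j,k\ge1}f_{j,k}(z)A_{j,k}(x,\omega),
\]
with finitely many $k$ for each $j$, such that $P\Phi=0$ modulo power series in $z$. Here the coefficients of $P$ are expanded around $T=a$. This condition is a system of transport equations
\begin{equation}\label{transport}
\partial_a(aA_{j+1,k})=\sum_{i\le j,\ l\ge k}D_{j,k}^{i,l}A_{i,l}.
\end{equation}
The $D_{j,k}^{i,l}$ are differential operators in $(x,\omega)$. Their coefficients are made of powers of $a$ and of derivatives of the potential at $x_3=ia\omega$.

The logarithmic terms of $b\sum u_n$ at $z=0$ solve \eqref{transport} as formal series in $a$ and $\log a$. These series converge. Indeed, by induction the right side of \eqref{transport} is a polynomial in $\log a$ whose coefficients are convergent Laurent series, and it can be integrated term by term. The constant of integration comes from a single $u_n$, so it is a \emph{polynomial in $\theta$ and $\omega$}, smooth in $y$. We extend the solution along the rays by \eqref{transport}, for $0<\lambda<1$. From now on $\Phi$ denotes this wave. By Proposition~\ref{logs}, $\Phi\ne0$.

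Fix a tip. Let $\cW$ be the set consisting of the nonzero $R_k$ and of the $\bar x_j$, $j\ge4$. From now on $\zeta=i\tau\omega$, so that $x_3=\lambda\zeta$ along the ray. As a function of $\lambda\in\C$, the potential is singular at $0$ and at two kinds of points. The \emph{fixed roots} are those of $(d\pm\lambda e-w)^2$, $w\in\cW\cup\{0\}$. The \emph{moving roots} are those of
\[
Q_\pm(\lambda)=(d\pm\lambda e-\lambda\zeta)^2\qquad\text{and}\qquad(w-\lambda\zeta)^2,\quad w\in\cW.
\]
Let $\cQ'\subset\cQ$ be the set of $\omega$ for which the moving roots are finite, simple, pairwise distinct, and different from $1$ and from the fixed roots. For the tip used in Section~\ref{s6}, it is the complement of a proper algebraic subset.

By \eqref{transport}, near $x(\lambda_1)$ the $A_{j,k}$ are finite sums of iterated integrals from $0$ to $\lambda_1$, with finite parts at $0$ and with coefficients polynomial in $\omega$. They can therefore be continued along any path of $\cQ'$ starting near $S^2$, by deforming the path of integration ahead of the moving roots. Given finitely many such paths of $\cQ'$, we take $\lambda_1<1$ so close to $1$ that no moving root approaches $[\lambda_1,1]$. The resulting waves are the \emph{branches} of $\Phi$. Two branches over the same $\omega$ differ by continuation along a loop in $\lambda$.

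\section{Proofs: the trace of the wave on the plane}\label{s5}

\subsection{The wave seen from $\Pi$}
We rewrite $\Phi$ as an incoming spherical wave, with phase $z_*=a_*-T$ and a distributional amplitude. Let $\Phi^J$ be the sum of the terms of $\Phi$ with $j\le J$.

\begin{lemma}\label{conv}
There are distributions $\mu_{j,k}(c,x',\omega)$ on $S^2$, supported at $\sigma_*$, such that for $g$ supported near $\sigma_*$ the difference
\[
\int\Phi^Jg\,d\sigma-\sum_{j\le J,\,k}f_{j,k}(z_*)\langle\mu_{j,k},g\rangle
\]
has $J$ derivatives in $(T,c,x')$ bounded by a Sobolev norm of $g$. The series $\Phi_*=\sum f_{j,k}(z_*)\mu_{j,k}$ is a nonzero wave with phase $z_*$. The linear map $\Phi\mapsto\Phi_*$ commutes with continuation in $\omega$ and in $\lambda$.
\end{lemma}

\begin{proof}
Choose Morse coordinates $w\in\R^2$ on the sphere, so that $a=a_*+|w|^2$. Averaging over circles gives $\int f_{j,k}(z)A_{j,k}\,g\,d\sigma=\int_0^\infty f_{j,k}(z_*+r)B(r)\,dr$, with $B$ smooth and compactly supported. Repeated integration by parts gives the expansion. Its coefficients are derivatives of $A_{j,k}$ and $g$ at $\sigma_*$, with factors rational in $\lambda$ along each ray. This proves the last assertion. Integration by parts in $\sigma$ and uniqueness of the expansion show that $\Phi_*$ is a wave.

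The first nonzero $aA_{j,k}$ is a polynomial in $\theta$ independent of $a$. It cannot vanish to infinite order along all the rays, since their starting points fill an open set. Hence, for some $(c,x',\omega)$, the Taylor series of $\Phi$ in $w$ is nonzero. Give weight $2$ to $z$ and weight $1$ to $w$. Among the terms of lowest weight, let $S(z,w)\log^kz$ be the one with the largest $k$. Take $g\,d\sigma=w^\beta dw$ near $0$. The term of lowest order containing $\log^kz_*$ in the expansion is then a power of $-z_*$ times
\[
\log^kz_*\int_{|w|<1}S(|w|^2-1,w)\,w^\beta\,dw.
\]
Since $S$ is quasi-homogeneous and nonzero, this integral is nonzero for some $\beta$.
\end{proof}

We say that a wave has \emph{order at least $m$} if its coefficients with $j<m$ vanish near the ray. Its coefficients with $j=m$ then solve $(2\nabla a_*\cdot\nabla+\Delta a_*)\mu=0$, which means that
\begin{equation}\label{lead}
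c\,|\xi'|\,\mu_{m,k}\quad\text{is constant along the rays.}
\end{equation}

\subsection{The vanishing condition}

\begin{proposition}\label{trace}
Let $\widetilde\Phi$ be a linear combination of branches of $\Phi$ over the same open subset of $\cQ'$, all with the same determination of the potential at the tip. If $\widetilde\Phi_*=\sum f_{j,k}(z_*)\tilde\mu_{j,k}$ has order at least $m$, then $\langle\tilde\mu_{m,k},1\rangle=0$ on the ray, for every $k$.
\end{proposition}

\begin{proof}
We fix a large integer $K$, then a much larger $L$, and we put
\[
J=K+3,\qquad T=t-ih,\qquad\ep=h^{1/L},\qquad t_1=\lambda_1\tau,
\]
with $h\to0^+$. We write $X\lessapprox Y$ if $X\le C\ep^{-C'}Y$ with $C'$ independent of $L$. All functions are holomorphic in $\omega$ and all bounds are locally uniform in $\omega$, so derivatives in $\omega$ cost nothing. We use the norms
\[
\cN_j(w)=\sup_t\sum_{i\le j}\big(\|\partial_{x'}^iw\|_{H^1}+\|\partial_{x'}^i\partial_tw\|_{L^2}\big).
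\]
By Hardy's inequality and Duhamel iteration, $P_0=\partial_t^2-\Delta_x+q/c$ satisfies the usual energy estimate and has propagation speed one. It commutes with $\partial_{x'}$ and with the rotations of $\eta$. Where the coefficients of $\cV$ are smooth, a source $\cV w$ therefore contributes to the norm $\cN_j$ of a solution at most a multiple of $\cN_{j-1}(w)$.

\step{Step 1: a model solution.} Let $\chi_1$ be a cutoff with small support, equal to one near $x(\lambda_1)$. We cut off $\cV$ outside a neighborhood of $\cC_0\cap\{t\ge t_1\}$. Let $P_0w_0=0$ with the Cauchy data of $\chi_1\Phi^J$ at $t_1$, and let $P_0w_{i+1}=-\cV w_i$ with zero data. We set $u=w_0+\dots+w_K$. Then $Pu=\cV w_K$, and $\cN_0(u)$ and $\cN_K(w_K)$ are bounded. This construction is linear in $\Phi$, and it continues holomorphically along the branches.

\step{Step 2: comparison with $\phi$.} A check denotes the mirror image in case (B), and zero in case (A). We claim that, for $\omega$ near $S^2$,
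\begin{equation}\label{compare}
\cN_K(\phi-u-\check u)\lessapprox h^{-C_1}\qquad\text{on }\cC_{\ep/2}\cap\{t\ge t_1\},
\end{equation}
where $C_1=C_0+1$ is independent of $K$. Let $\chi_0$ be a cutoff to a thin neighborhood of $\{x(\lambda):0\le\lambda\le\lambda_1\}$, and let $w=\phi-\chi_0\Phi^J-\check\chi_0\check\Phi^J$. We first bound $\cN_K(w)$ on the section $t=2\ep$ of $\cC_\ep$. We cover this section by balls of radius $4\ep$, and distinguish two cases.

Suppose that the center is at distance at least $100\ep$ from $\{\xi=0\}$ and from its mirror image. Then the derivatives of $\chi_0\Phi^J$ are $\lessapprox1$. The vector $(\ep^j\partial_{x'}^j\psi)_{j\le K}$, rescaled by $32\ep$, solves a system as in Proposition~\ref{cont} with coefficients $O(\ep)$. Its $L^2$ norm is $\lessapprox1$, by difference quotients. The proposition and Cauchy's inequality give the bound $h^{-C_1}$.

Otherwise the ball is within $O(\ep)$ of a point $\xi=0$, $y=y_0$, up to the mirror symmetry. We expand the $u_n$ in $y-y_0$ and call $\psi_n$ the part of total degree $n$. Let $r=\psi-\sum_{n<M}\psi_n$. After rescaling by a large multiple of $\ep$, the vector formed by the $\ep^{-n/2}\psi_n$, $n<M$, and by $\ep^{-M/2}r$ is bounded in $L^2$, by Lemma~\ref{exp}. It solves a triangular system as in Proposition~\ref{cont}, with coefficients $O(\ep^{1/2})$. Hence the continuation of $r$ is $O(\ep^{M/2}h^{-C_0})$. On the section we have $a\ge\ep$, so each further derivative costs at most $h^{-1}$, by Cauchy's inequality and the equation. By the analysis of \eqref{ode} and the definition of $\Phi$, the difference $b\sum_{n<M}\psi_n-\Phi^J$ has two parts. The first has $J$ derivatives $\lessapprox1$. The second consists of terms $f_{j,k}(z)$, $j\le J$, whose coefficients are $O(\ep^{M-C})$ together with $J$ derivatives, with $C$ independent of $M$. For $M$ large we get $\cN_K(w)\lessapprox1$ on the ball.

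Now consider $\cC_\ep\cap\{2\ep\le t\le t_1\}$. There $a\ge\ep$, so the derivatives of the coefficients of $\cV$ are $\lessapprox1$. The first $K$ derivatives of $Pw$ are $\lessapprox1$, by \eqref{transport} and because $z$ stays away from $0$ where $\chi_0\ne1$. Proposition~\ref{cont} gives $\cN_0(w)\lessapprox h^{-C_1}$. We write $P_0w=Pw-\cV w$ and apply the energy estimate $K$ times, shrinking the cone by $\ep/(4K)$ each time. This gives $\cN_K(w)\lessapprox h^{-C_1}$ up to time $t_1$. At that time $(\chi_0-\chi_1)\Phi^J$ is uniformly smooth on the section of the cone. The same argument applied to $\phi-u-\check u$ then proves \eqref{compare}.

\step{Step 3: a functional measuring the trace.} The function $\varpi=x'+(c/\alpha)\nabla|\xi'|$, with values in $\Pi$, is constant along $\nabla a_*$. Take nonzero bump functions $\chi,F_0\ge0$ supported near the origin. Set $F=F_0^{(K)}$ and
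\[
G=\frac1{c\,|\xi'|}\ \chi\Big(\frac{\varpi-\bar x}{\ep^2}\Big)F\Big(\frac{a_*-t}h\Big).
\]
For $t\ge t_1$, the support of $G$ lies well inside $\cC_{\ep/2}$. Let $\Box G=(\partial_t^2-\Delta_x)G$, computed for $c>0$. The terms with $F''$ and $F'$ cancel, by $|\nabla a_*|=1$ and by the transport equation behind \eqref{lead}. Thus $\Box G$ is $c^{-1}F((a_*-t)/h)$ times a function of $(c,x')$ whose derivatives are $\lessapprox1$. Define
\[
\cT(w)=\int_{t=t_1}(w\,\partial_tG-G\,\partial_tw)\,dx+\iint_{t>t_1}\Big(w\,\Box G+G\Big(\frac qc+\cV\Big)w\Big)dx\,dt.
\]
Since $P\phi=0$, Green's formula shows that $\cT(\phi)$ is a multiple of the integral of $cG\,\phi$ over $\{c=0\}$. Hence $\cT(\phi)=0$. In case (B) we also have $\cT(\check u)=\cT(u)$.

The vector field $Y=(1-\alpha^2)^{-1}\nabla|\xi'|\cdot\nabla_{x'}$ satisfies $Ya_*=1$, so
\begin{equation}\label{ibp}
F\big((a_*-t)/h\big)=h^KY^K\big[F_0\big((a_*-t)/h\big)\big].
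\end{equation}
Therefore $|\cT(w)|\lessapprox h^{j-1}\cN_j(w)$ for $j=0$ and for $j=K$. Let $C_2=C_1+2$. For $L$ large, \eqref{compare} gives $\cT(u)=O(h^{K-C_2})$ for $\omega$ near $S^2$, and Step 1 gives $\cT(u)=O(h^{-C_2})$ along the branches.

Let $\tilde u$ be the model solution of $\widetilde\Phi$. The three balls inequality for holomorphic functions, iterated along the paths, yields $\cT(\tilde u)=O(h^{\vartheta K-C_2})$. The exponent $\vartheta>0$ depends only on the paths. We can thus choose $K\ge m+2$ such that
\begin{equation}\label{small}
\cT(\tilde u)=O(h^{m+1}).
\end{equation}

\step{Step 4: evaluation of the functional.} Let $\cN_j'$ be the norm $\cN_j$ of $(1-\Delta_\sigma)^{-M}\tilde u$, with $M$ large. By Lemma~\ref{conv} and the assumption on the order,
\[
\cN'_j\lessapprox1+h^{m-j-1/2}\qquad(j\le K)
\]
at time $t_1$. The bound persists for $t\ge t_1$. Indeed $P_0$ commutes with $\Delta_\sigma$, and smooth multipliers are bounded on $H^{-2M}(S^2)$.

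We insert \eqref{ibp} in the double integral of $\cT(\tilde u)$ and integrate by parts. The functions which replace $G$ and $\Box G$ have space-time $L^2$ norm $\lessapprox h^{1/2}$, even after multiplication by $c^{-1/4}$. The term $q/c$ sees only the spherical mean of $\tilde u$, to which we apply $\|c^{-3/4}f\|\le C\|f\|^{1/4}\|\nabla f\|^{3/4}$. The double integral is therefore
\[
\lessapprox h^{K+1/2}\Big(\cN'_{K-1}+(\cN'_{K-1})^{1/4}(\cN'_K)^{3/4}\Big)\lessapprox h^{m+1/4}.
\]
In the integral at $t=t_1$ we apply Lemma~\ref{conv}, use the coordinates $(a_*,\varpi)$ in place of $(c,x')$, and integrate by parts once in $a_*$. Up to an error $\lessapprox h^{m+1}$, we obtain a nonzero constant times
\[
\ep^{2\dim\Pi}\sum_k\big(\langle\tilde\mu_{m,k},1\rangle+O(\ep^2)\big)\int f_{m-1,k}(r+ih)F(r/h)\,dr,
\]
with $\tilde\mu_{m,k}$ taken at $x(\lambda_1)$. The function $F$ is orthogonal to polynomials of degree less than $K$. Hence the last integral is $h^m$ times a polynomial in $\log h$ of degree $k-1$. Its leading coefficient is a nonzero multiple of $\int(r+i)^{m-K-1}F_0(r)\,dr$, which is not zero if the support of $F_0$ is small. For $L$ large, all this is compatible with \eqref{small} only if every $\langle\tilde\mu_{m,k},1\rangle$ vanishes.
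\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{pos} and of Corollary \ref{top}}\label{s6}

Let $m$ be the smallest index such that some $\mu=\mu_{m,k}$ is not identically zero, all tips being considered. We choose a tip on whose ray $\mu\not\equiv0$. This is an open condition, so after moving $e$ slightly we may also assume that
\begin{equation}\label{generic}
\begin{gathered}
d\times e\ne0,\qquad d\cdot e\ne0,\qquad|d-w|\ne|d|\ \text{ for }w\in\cW,\\
w\mapsto e\cdot w\ \text{ is injective on }\cW\cup\{0\},\qquad w\mapsto e\cdot w/w^2\ \text{ is injective on }\cW\cup\{d\}.
\end{gathered}
\end{equation}
By \eqref{lead}, continuation in $\lambda$ does not change $\mu$. All the branches of $\Phi_*$ thus have order at least $m$, and $\mu$ is a \emph{single-valued} holomorphic function of $\omega\in\cQ'$.

\subsection{A pinch}
Let $\lambda_0\notin\R$ be a root of $(d+\lambda e)^2$, and let $\nu=d+\lambda_0e$. By \eqref{generic}, no other fixed quadratic vanishes at $\lambda_0$. We have $\nu^2=0$ and $\nu\cdot d=-\lambda_0\,\nu\cdot e\ne0$. Moreover $\nu\cdot w\ne0$ for every real vector $w$ with $e\cdot w\ne0$. The condition $Q_+(\lambda_0)=0$ defines the parabola
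\begin{equation}\label{parabola}
\zeta^2=-\tau^2,\qquad2\nu\cdot\zeta=-\lambda_0\tau^2,
\end{equation}
whose direction at infinity is $\nu$. We call $\lambda_+$ the root of $Q_+$ which equals $\lambda_0$ on this curve, and $\lambda_-$ the other one.

The two non-constant coefficients of $Q_+$ are affine coordinates for $(d\cdot\zeta,e\cdot\zeta)\in\C^2$. The quadric is a double cover of this plane, branched along an ellipse. The ellipse is different from the line $\{Q_+(1)=0\}$ and from the discriminant of $Q_+$, which is a parabola. A path that goes to a generic point of one of these two curves, circles it once and comes back therefore lifts to a loop in $\cQ'$. This provides two kinds of loops: along the first, $\lambda_+$ winds once around $1$; along the second, $\lambda_+$ and $\lambda_-$ are exchanged.

\begin{lemma}\label{pinch}
At all but finitely many points $\omega_1$ of \eqref{parabola}, the equality $\lambda_+=\lambda_0$ is the only violation of the conditions defining $\cQ'$. Near such a point there is a branch of $\Phi$ whose path of integration crosses the segment $[\lambda_0,\lambda_+]$ an odd number of times.
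\end{lemma}

\begin{proof}
The conditions are algebraic, so it suffices to check them as $\zeta\to\infty$ on the parabola. The roots of $(w-\lambda\zeta)^2$ behave like $w^2/(2w\cdot\zeta)\to0$ and $-2w\cdot\zeta/\tau^2\to\infty$. Each of $Q_\pm$ has a root which behaves like $d^2/(2d\cdot\zeta)$. These two roots are distinct. Indeed, a common root of $Q_\pm$ equals $e\cdot d/e\cdot\zeta$, and this would force $d^2=-2\lambda_0\,e\cdot d$, whereas $\lambda_0\notin\R$. The other root of $Q_-$ tends to $-\lambda_0$ without being equal to it, since $Q_-(-\lambda_0)=-2\lambda_0^2\tau^2$. Together with \eqref{generic}, this proves the first assertion.

The integral of $(\lambda-\lambda_+)^{-1}-(\lambda-\lambda_0)^{-1}$ along the path is $2\pi i$ times the algebraic number of crossings, plus a term depending only on the endpoints. A loop of the first kind changes it by $\pm2\pi i$. Hence both parities occur.
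\end{proof}

Let $D$ be a small disc centered at $\lambda_0$, and let $\omega$ be close to $\omega_1$. The characteristic lines of the phase $z_*$ which pass through the tip are indexed by $\sigma$. On them we have
\[
X:=x_1=x_0+(\lambda-1)p,\qquad X':=x_1-x_3=X-\lambda\zeta.
\]
In both cases (A) and (B), $p=p(\sigma)$ runs over a sphere, with $p(\sigma_*)=e$ and with tangent plane $e^\perp$ at this point. For an affine function $X(\lambda)$ with derivative $p$, the vector
\[
\mathbf k_X=\frac{X^2p-(X\cdot p)X}{\big(X^2p^2-(X\cdot p)^2\big)\sqrt{X^2}}
\]
is a primitive of $-X/(X^2)^{3/2}$, and $\mathbf k_X^2$ is independent of $\lambda$. We introduce the elliptic integral
\[
\kappa(p,\omega)=\oint_{\partial D}\mathbf k_X\cdot\mathbf k_{X'}\,d\lambda.
\]

\begin{lemma}\label{mono}
Let a wave with phase $z_*$ and order at least $j$ be continued twice around $\partial D$. The difference between the new wave and the old one has order at least $j+3$. On the ray, its coefficients of index $j+3$ are $\pm C\kappa$ times the old coefficients of index $j$. The constant $C$ is nonzero, and the sign is that of the determination of $\sqrt{X^2}\sqrt{X'^2}$.
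\end{lemma}

\begin{proof}
Dividing by $b$, we return to the equation $\Delta\psi=W\psi$ in $\C^{3N}$, where $W$ is the potential minus $E$. We have $(\nabla z_*)^2=0$. A dot denotes the derivative along the straight lines generated by $\nabla z_*$, so that $\dot T=1$. By prescribing data on a transversal hypersurface, we can write any wave as a formal sum of series $\sum_if_{i,k}(z_*)A_i$, where the $A_i$ now depend on all the variables and $A=\sum\hbar^iA_i$ solves
\[
2\dot A+(\Delta z_*)A=\hbar(W-\Delta)A.
\]
The monodromy of this system is a power series in the formal parameter $\hbar$. Its coefficients are differential operators which do not depend on $A$. It suffices to compute them on holomorphic amplitudes with nonvanishing first term, and the result then holds for distributions as well.

Write $A=A^0e^S$, where $A^0$ solves the system for $W=0$ with the same data. It is holomorphic for $\lambda\in D$. The series $S=\sum_{i\ge1}\hbar^iS_i$ satisfies
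\[
2\dot S=\hbar\big(W-\Delta S-2\nabla\log A^0\cdot\nabla S-(\nabla S)^2\big).
\]
Consider sums of a function holomorphic in $D$ and of a function, defined near $\partial D$, which changes sign after one turn. This class contains $W$. It is stable under differentiation, integration along the lines, and multiplication by functions holomorphic in $D$. Its elements are unchanged after two turns. Hence $S_1$ and $S_2$ have no monodromy, while $S_3$ increases by $-\frac12\oint(\nabla S_1)^2dT$.

The Hessian $\mathsf H$ of $z_*$ satisfies $\dot{\mathsf H}=-\mathsf H^2$, and $V=2\nabla S_1$ satisfies $\dot V+\mathsf HV=\nabla W$. Therefore $V=\dot\delta-\mathsf H\delta$ for a solution of $\ddot\delta=\nabla W$, and $\delta$ belongs to the class above. The difference $\dot\delta^2-V^2$ is the derivative of $\delta\cdot\mathsf H\delta$, so $\oint V^2dT=\oint\dot\delta^2dT$.

Up to a vector holomorphic in $D$, $\dot\delta/\tau$ has the component $\mathbf k_{X'}-Z\mathbf k_X$ for electron 1, the component $-\mathbf k_{X'}$ for electron 3, and no others. Since $\mathbf k_X^2$ and $\mathbf k_{X'}^2$ are constant, only the term $-2Z\,\mathbf k_X\cdot\mathbf k_{X'}$ contributes to $\oint\dot\delta^2dT$.
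\end{proof}

We denote by $d\kappa$ the differential in $p$ at $p=e$, restricted to $e^\perp$.

\begin{lemma}\label{trans}
For $\omega$ in a nonempty open subset of $\cQ'$, the analytic continuations of $d\kappa$ along loops of $\cQ'$ span infinitely many different lines.
\end{lemma}

\begin{proof}
Let $\lambda_0$ and $\nu=X(\lambda_0)$ now depend on $p$, and put
\[
p'=p-\zeta,\qquad\nu'=X'(\lambda_0),\qquad A=\nu'^2,\qquad B=\nu'\cdot p'.
\]
Where $A=0$ and $B\ne0$, the integral $\kappa$ is a residue:
\begin{equation}\label{res}
\kappa=\pm\pi i\,\frac{\nu\cdot\nu'}{\big((\nu\cdot p)B\big)^{3/2}},\qquad2\nu\cdot\nu'=\lambda_0^2\tau^2\ne0.
\end{equation}
For $p=e$, the function $B$ is a non-constant polynomial on the parabola \eqref{parabola}, so it has a zero there. We claim that $dA\wedge dB\ne0$ at this point.

There $d=\nu'-\lambda_0p'$ gives $\nu'\cdot d=0$ and $\lambda_0^2p'^2=d^2$. For a variation $\dot p\perp e$, we have $\dot\lambda_0=-(\lambda_0-1)\,d\cdot\dot p/\nu\cdot e$ and $\dot\nu'=(\lambda_0-1)\dot p+\dot\lambda_0p'$. Thus $\dot A=2(\lambda_0-1)\nu'\cdot\dot p$. If $\dot A=0$, then $\lambda_0p'\cdot\dot p=-d\cdot\dot p$, and
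\[
\dot B=-(\lambda_0-1)(d\cdot\dot p)\Big(\frac1{\lambda_0}+\frac{d^2}{\lambda_0^2\,\nu\cdot e}\Big)=\frac{(\lambda_0-1)(d\cdot e)}{\lambda_0\,\nu\cdot e}\ d\cdot\dot p.
\]
So $\dot A=\dot B=0$ implies that $\dot p$ is orthogonal to $d$, $e$ and $\nu'$. These three vectors are independent, because the nonzero null vector $\nu'\perp d$ cannot lie in the span of $d$ and $e$. This proves the claim.

By \eqref{res}, it follows that $\kappa\,d\kappa\wedge dA\ne0$ at all but finitely many points of the parabola. We take $\omega_1$ among these points, and such that Lemma~\ref{pinch} applies. A loop of the second kind transforms $\kappa$ into the integral $\kappa'$ around an arc joining $\lambda_0$ to $\lambda_-$. The two cycles have an odd intersection number $l$. By the Picard--Lefschetz formula \cite{AGV}, near $(e,\omega_1)$,
\[
\kappa'=\pm\frac l{\pi i}\,\kappa\log A+\text{a holomorphic function}.
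\]
Hence $d\kappa\wedge d\kappa'=\pm l\kappa\,d\kappa\wedge dA/(\pi iA)+O(1)$, which is nonzero near $\omega_1$. Turning around the parabola produces all the covectors $d\kappa'+2jl\,d\kappa$, $j\in\mathbb Z$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{main}]
Start from the branch given by Lemma~\ref{pinch}. Let $\Phi^{(j)}$ be its continuation along a small loop on which $\lambda_+$ turns $2j$ times around $\lambda_0$. This does not change the potential at the tip. The new path of integration is the old one, with $2j$ turns around $\partial D$ inserted at each entrance into $D$ and $2j$ opposite turns inserted at each exit. Therefore
\[
\Phi_*^{(j)}=M_r^j\cdots M_1^j\,\Phi_*^{(0)},
\]
where, by Lemma~\ref{mono}, each $M_i-1$ raises the order by three and multiplies the leading coefficients by $\pm C\kappa$. The product $\sqrt{X^2}\sqrt{X'^2}$ changes sign exactly across $[\lambda_0,\lambda_+]$. The two signs belonging to one passage through $D$ thus cancel if the passage crosses this segment an even number of times, and they add up otherwise. The sum $s$ of all the signs is twice an odd number. In particular $s\ne0$.

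For $n\ge0$, consider
\[
\widetilde\Phi=\sum_{j=0}^n(-1)^{n-j}\binom nj\Phi^{(j)}.
\]
We expand $M_i^j=\sum_l\binom jl(M_i-1)^l$. The $n$-th difference kills the polynomials in $j$ of degree less than $n$. Hence $\widetilde\Phi_*$ has order at least $m+3n$, and its coefficient of index $(m+3n,k)$ is $(sC\kappa)^n\mu$. Proposition~\ref{trace} gives
\[
\langle\mu,\kappa^n\rangle=0\qquad\text{for all }n\ge0\text{ and all }\omega\text{ near }\omega_1.
\]

The distribution $\mu$ is supported at $p=e$. Let $n$ be its order for generic $\omega$, and let $S_\omega\ne0$ be its principal symbol. This is a homogeneous polynomial of degree $n$ in two variables, and it is single-valued on $\cQ'$. We obtain
\[
n!\,S_\omega(d\kappa)=\big\langle\mu,(\kappa-\kappa(e,\omega))^n\big\rangle=0.
\]
The same identity then holds for all the continuations of $d\kappa$. But $S_\omega$ vanishes on at most $n$ lines, which contradicts Lemma~\ref{trans}.
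\end{proof}

\begin{proof}[Proof of Theorem \ref{pos}]
If $N\le2$, the spatial part of $\Psi$ is the ground state without symmetry constraint. It is positive everywhere by the Perron--Frobenius theorem and Harnack's inequality \cite{Simon}. Let $N\ge3$. If $\rho_\Psi(x_0)=0$, every spin component of $\Psi$ vanishes on $\{x_1=x_0\}$. By Theorem~\ref{main}, the system is then an atom with nucleus at $x_0$. This is excluded by \cite[Theorem 1.2]{FHHS08}, according to which an atomic ground state with given numbers of up and down spins has positive density at the nucleus.
\end{proof}

\begin{proof}[Proof of Corollary \ref{top}]
We have $\rho^{\rm top}_\Psi\equiv0$ if and only if every spin component vanishes on all the planes $\{x_i=x_j\}$. By Theorem~\ref{main}, this means that $\Psi$ is antisymmetric in the positions alone. Equivalently, $\Psi$ is symmetric in the spins, that is, it has total spin $N/2$.
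\end{proof}

\section{Proof of Theorem \ref{ks}}\label{s7}

The density $\rho$ is bounded. By \cite[Theorem 1.1]{FHHS07}, $\rho\exp(\sum_kZ_k|x-R_k|)$ is locally $C^{1,1}$. By Theorem~\ref{pos}, its logarithm is locally $C^{1,1}$ too. Hence $B=\nabla\log\rho$ belongs to $L^\infty_{\rm loc}\cap H^1_{\rm loc}$, and
\begin{equation}\label{vw}
\frac{\Delta\sqrt\rho}{\sqrt\rho}=\frac12\dive B+\frac14|B|^2\in v+L^\infty_{\rm loc}.
\end{equation}

\step{A multiplier for the Pauli constraint.} Let $\mathcal G$ be the convex set of real operators $\gamma\ge0$ with density $\rho$ and finite kinetic energy. Let $\gamma$ minimize $\tr(-\Delta\gamma)$ on $\mathcal G\cap\{\gamma\le2\}$. It exists by \cite[Theorem 4.4]{Lieb}, after averaging over spin and complex conjugation. For a wide Gaussian $g$ of integral $(2\pi)^3$, the operator $\sqrt\rho\,g(-i\nabla)\sqrt\rho$ belongs to $\mathcal G$ and has norm less than $2$. By the Moreau--Rockafellar sum rule in the trace class, there is then a bounded operator $M\ge0$, with $M(2-\gamma)=0$, such that $\gamma$ minimizes $\tr((-\Delta+M)\gamma)$ on all of $\mathcal G$.

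The operator $M$ has finite rank and commutes with $\gamma$. Write $\gamma=\sum_i|\phi_i\rangle\langle\phi_i|$ with orthogonal real $\phi_i$ and $M\phi_i=m_i\phi_i$, and let $D=\operatorname{diag}(m_i)$. The map $u=(\phi_i/\sqrt\rho)_i$ takes values in the unit sphere of $\ell^2$, and
\[
\tr(-\Delta\gamma)=\int|\nabla\sqrt\rho|^2+\int\rho|\nabla u|^2.
\]
Every sphere-valued map of finite energy defines a competitor in $\mathcal G$. The first variation gives
\begin{equation}\label{hm}
-\Delta u-B\cdot\nabla u+Du=Wu,\qquad W=|\nabla u|^2+u\cdot Du\in L^1_{\rm loc}.
\end{equation}
In other words $(-\Delta+v_{\rm ks})\phi_i=-m_i\phi_i$, where $v_{\rm ks}=\Delta\sqrt\rho/\sqrt\rho-W$. The second variation along $((1-t^2f^2/\rho)^{1/2}u,\ tf/\sqrt\rho)$ gives
\begin{equation}\label{stab}
\int|\nabla f|^2+\int v_{\rm ks}f^2+\langle f,Mf\rangle\ge0
\end{equation}
for compactly supported Lipschitz $f$. By Fatou's lemma, this extends to compactly supported $f\in H^1$.

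\step{$W$ is locally bounded.} For a small vector $k$ and a function $f$, put $\delta f=f(\cdot+k)-f$ and $\bar f=(f(\cdot+k)+f)/2$. Let $w=\delta u$. Then $w\cdot\bar u=0$ and $|\bar u|\le1$, and $w=O(|k|)$ in $L^2_{\rm loc}$. We apply $\delta$ to \eqref{hm} and test against $\chi^2w$, with $\chi\in C_c^\infty$. The term $(\delta W)\bar u$ drops out, and we get
\[
\int|\nabla(\chi w)|^2\le\int\Big(\overline W-\frac12\dive\bar B\Big)\chi^2|w|^2+\int\chi^2\,\delta B\cdot(w\cdot\nabla\bar u)+C|k|^2.
\]
By \eqref{stab} and its translate, applied to $f=|\chi w|$, the first integral on the right is at most $\int|\nabla|\chi w||^2+C|k|^2$. On the other hand,
\[
|\nabla(\chi w)|^2-|\nabla|\chi w||^2\ge\chi^2|\bar u\cdot\nabla w|^2=\chi^2|w\cdot\nabla\bar u|^2.
\]
Since $\delta B=O(|k|)$ in $L^2_{\rm loc}$, we obtain $\|\chi\,w\cdot\nabla\bar u\|_{L^2}\le C|k|$. Letting $k\to0$ along the coordinate axes gives $\nabla u\in L^4_{\rm loc}$. Elliptic regularity in \eqref{hm} then gives successively $\nabla u\in L^6_{\rm loc}$, $\nabla u\in L^p_{\rm loc}$ for every finite $p$, and $\nabla u\in L^\infty_{\rm loc}$. By \eqref{vw}, $v_{\rm Hxc}=v_{\rm ks}-v$ is locally bounded.

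\step{The Aufbau principle.} By \eqref{stab}, $h_{\rm ks}$ is well defined and $h_{\rm ks}+M\ge0$. For $\chi\in C_c^\infty$, the quadratic form of $h_{\rm ks}$ at $\chi\phi_i$ equals $\int(|\nabla\chi|^2-m_i\chi^2)\phi_i^2$. Applying this to differences of large cutoffs shows that $\phi_i$ lies in the form domain, so that $h_{\rm ks}\phi_i=-m_i\phi_i$. This gives the upper bound in \eqref{aufbau}. The range of $M$ is invariant under $h_{\rm ks}$, and $h_{\rm ks}\ge0$ on its orthogonal complement. The negative spectral subspace is thus contained in the range of $M$, on which $\gamma=2$. This gives the lower bound. \qed

\end{document}
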